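# Two entropies control all entropy productions for genuinely nonlinear 2×2 systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system of two conservation laws has infinitely many entropies, and the regularity theory of its bounded weak solutions relies on infinite families of them. Recent convex integration results show that the physical entropy cannot replace such a family. We prove that two entropies can, for strictly hyperbolic, genuinely nonlinear systems and solutions of small oscillation. If the productions of two entropies satisfying an explicit open condition are signed measures, then the solution belongs to $B^{1/3}_{3,\infty,\mathrm{loc}}$, and every entropy production is dominated by these two. If both productions vanish, the solution is locally Lipschitz. The condition holds for the energy and the dual entropy used by DiPerna for the $p$-system. As an application, we show that on $C^1$ domains the energy conserving solutions of Lorent and Peng never have a dual entropy production of one sign. This answers their question for such domains.

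## 1 Introduction

### 1.1 Systems of two conservation laws and their entropies

Isentropic gas dynamics and one-dimensional elasticity are the basic examples of systems
$$U_t+F(U)_x=0\quad\text{in }\mathcal D'(\Omega),\qquad U:\Omega\subset\mathbb R^2\to\mathbb R^2. \tag{1}$$
Throughout, $\Omega$ is open and $F$ is smooth near a state $U_*$. The system is strictly hyperbolic and genuinely nonlinear there, so $DF$ has eigenvalues $\lambda_1<\lambda_2$ and eigenvectors $r_i$ with $\nabla\lambda_i\cdot r_i=1$. A function $\eta$ is an *entropy* with flux $q$ if $\nabla q=\nabla\eta\,DF$. Its *production* is the distribution $\mu_\eta=\eta(U)_t+q(U)_x$.

The entropies of (1) depend on two arbitrary functions of one variable. This abundance underlies DiPerna's compactness theorem [DP1] and the kinetic formulation of Perthame and Tzavaras [PT]. It is also essential in the Liouville theorem of Ancona, Marconi and Talamini [AMT], and in Talamini's results on time regularity and strong traces [T1, T2]. We ask how many entropies are really needed.

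For Burgers' equation, one entropy inequality implies all the others [Pa, DOW]. Finiteness of all productions gives the optimal regularity $B^{1/3}_{3,\infty}$ [GP]. For the planar eikonal equation, two vanishing productions force rigidity [LP1]. Two finite productions give $B^{1/4}_{4,\infty}$ regularity [GL] and finiteness of all smooth productions [Co].

For systems, one entropy is not enough. Krupa [Kr] constructed wild entropy solutions of a $p$-system that is not genuinely nonlinear. Lorent and Peng [LP3] then constructed energy conserving ones in the genuinely nonlinear case, with arbitrarily small oscillation, settling a question from [KMS].

The closest positive result is DiPerna's theorem [DP2], revisited in [LP2]. It says that two particular entropies of the $p$-system give compactness at small oscillation. That theorem is qualitative, and gives no bound on the remaining productions.

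### 1.2 Two entropies are enough

Let $\mathcal C_i(\nu)$ be the integral curve of $r_i$ with $\mathcal C_i(0)=U_*$, and set $\Lambda=\lambda_2(U_*)-\lambda_1(U_*)$.

**Definition 1.** Two smooth entropies $\eta_1,\eta_2$ form a *controlling pair* at $U_*$ if the span of $1,U_1,U_2,\eta_1,\eta_2$ contains functions $\theta_1,\theta_2$ such that
$$\theta_i(\mathcal C_i(\nu))=\tfrac12\nu^2+O(\nu^3),\qquad \theta_i(\mathcal C_j(\nu))=\gamma_i\nu^3+O(\nu^4)\quad(j\ne i), \tag{2}$$
and
$$9\Lambda^2|\gamma_1\gamma_2|<1. \tag{3}$$

**Remark 2.** Functions satisfying (2) exist exactly when the matrix $(D^2\eta_j(U_*)[r_i,r_i])_{i,j}$ is invertible.

Every smooth entropy $\eta_1$ with $D^2\eta_1(U_*)>0$ belongs to a controlling pair. Indeed, a Goursat problem [Da, Chapter 12] gives an entropy $\eta_2$ equal to $\nu^2/2$ on $\mathcal C_1$ and to $0$ on $\mathcal C_2$, and then $\gamma_1=0$. Replacing $\eta_2$ by $\eta_1+\varepsilon\eta_2$ makes both entropies strictly convex.

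Write $D^\xi U=U(\cdot+\xi)-U$. Recall that $U\in B^{1/3}_{3,\infty,\mathrm{loc}}(\Omega)$ means $\int_K|D^\xi U|^3=O(|\xi|)$ for each compact $K\subset\Omega$.

**Theorem 3.** *Let $\eta_1,\eta_2$ be a controlling pair at $U_*$. There are $\delta,C>0$ such that, for every solution of (1) with values in $\overline B_\delta(U_*)$, the following are equivalent:*

*(A) $\mu_{\eta_1}$ and $\mu_{\eta_2}$ are locally finite measures;*

*(B) $U\in B^{1/3}_{3,\infty,\mathrm{loc}}(\Omega)$;*

*(C) $\mu_\eta$ is a locally finite measure for every entropy $\eta\in C^2(\overline B_\delta(U_*))$.*

*In this case, with $\mu=|\mu_{\eta_1}|+|\mu_{\eta_2}|$,*
$$\limsup_{\xi\to0}\frac1{|\xi|}\int\zeta\,|D^\xi U|^3\le C\int\zeta\,d\mu\qquad\text{for all }0\le\zeta\in C_c^\infty(\Omega), \tag{4}$$
*and every entropy in (C) satisfies*
$$|\mu_\eta|\le C\|D^2\eta\|_\infty\,\mu\qquad\text{as measures}. \tag{5}$$

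No sign is imposed on the productions. A single shock shows that the exponent $1/3$ is optimal and that both sides of (4) have the same order in the shock strength. By (5), if the two productions lie in $L^p$, or are concentrated on a given set, then the same holds for all productions.

**Theorem 4.** *Let $\eta_1,\eta_2$ be a controlling pair and let $\delta$ be small enough. If $U$ solves (1) with values in $\overline B_\delta(U_*)$ and $\mu_{\eta_1}=\mu_{\eta_2}=0$, then $U$ is locally Lipschitz, with $|\nabla U|\le C/\operatorname{dist}(\cdot,\partial\Omega)$.*

Our proofs use both the smallness of the oscillation and condition (3). We do not know whether either can be removed.

### 1.3 On energy conserving solutions of the $p$-system

Consider
$$v_t-u_x=0,\qquad u_t-\sigma(v)_x=0, \tag{6}$$
where $\sigma$ is smooth, $\sigma'(v_*)=c^2$ with $c>0$, and $\sigma''(v_*)\ne0$. Let $\Sigma'=\sigma$. The entropies of [DP2] are the energy $\frac12u^2+\Sigma(v)$ and the dual entropy $uv$. They form a controlling pair, since the left side of (3) equals $1/4$ (see Appendix A).

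Energy conserving solutions of (6) correspond locally to Lipschitz maps $\psi$ with
$$D\psi=(\psi_t,\psi_x)=X(u,v):=\begin{pmatrix}\sigma(v)&u\\ u&v\\ u\sigma(v)&\frac12u^2+\Sigma(v)\end{pmatrix}\quad\text{a.e.} \tag{7}$$
By [LP3, Theorem 1.1(a)], for each $\delta>0$ there is a matrix $X_0$ with the following property. Every nonempty bounded open set $\Omega$ carries a non-affine Lipschitz solution of (7) with $U=(u,v)\in B_\delta(U_*)$ and $\psi(z)=X_0z$ on $\partial\Omega$.

Lorent and Peng show that $\mu_{uv}\neq0$ for these solutions. Hence at least one of the convex entropies $\frac12u^2+\Sigma(v)\pm\varepsilon uv$ violates its entropy inequality. They leave the following open [LP3, Section 1.1].

**Question 5.** Can one of these two inequalities hold? Equivalently, can $\mu_{uv}$ have a sign?

We give a negative answer whenever the boundary contains a spacelike arc in the sense below. This covers all $C^1$ domains and all rectangles with sides parallel to the axes. We do not treat arbitrary open sets.

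**Theorem 6.** *There is $\delta>0$ with the following property. Let $\Omega$ be bounded and open, and suppose that near some boundary point it coincides with $\{t>g(x)\}$, where $g$ is Lipschitz and $|g'|\le1/(2c)$. Let $\psi$ be a Lipschitz solution of (7) with $U\in\overline B_\delta(U_*)$ and $\psi(z)=X_0z$ on $\partial\Omega$, for some matrix $X_0$. If $\mu_{uv}$ has a sign, or is a finite measure on $\Omega$, then $\psi$ is affine.*

**Corollary 7.** *For every $\delta>0$, system (6) has an energy conserving solution in a disc, with values in $B_\delta(U_*)$, that is not in $B^{1/3}_{3,\infty,\mathrm{loc}}$. Thus the pair in Theorem 3 cannot be replaced by the energy alone.*

## 2 Proof sketch

### 2.1 Entropies frozen at a state

For each state $\bar U$ we form linear combinations of the two conservation laws and the two given entropies that vanish at $\bar U$. In Riemann coordinates, they resemble the mass and energy laws of two Burgers equations. The two equations are coupled, and (3) bounds the cubic part of the coupling. The other coupling terms are handled by transversality of the characteristic families.

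### 2.2 Ideas in the proof of Theorem 3

We first prove a fourth-order estimate on increments. It is a quantitative form of DiPerna's moment argument [DP2], and uses the div-curl estimate for increments as in [GP, GL]. We freeze the entropies at the local mean of $U$ on a scale $H$, and measure increments on the scale $\kappa H$. The resulting error is of order $\kappa^{4/3}$, which is small enough to iterate.

To pass from fourth to third powers, we divide a localized version of Varadhan's interaction functional [Ta, Chapter 22] by the local standard deviation of a Riemann invariant. The evolution of this weight is controlled by the same two entropies. We mollify on a third, much finer scale $rH$, at the price of a factor $r^{-1/2}$. The fourth-order estimate supplies a factor $r^{3/4}$, which more than compensates.

### 2.3 Ideas in the proofs of Theorems 4 and 6

When all entropies are conserved, the kinetic entropies of [PT] show that each superlevel set of a Riemann invariant is a union of level curves of a stream function. Curves belonging to different levels are transversal. As in the work of Jabin, Otto and Perthame [JOP] on the eikonal equation, this forces a Lipschitz bound.

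For Theorem 6 we blow up at the boundary, following Vasseur [V]. The limit has a strong trace, and this is incompatible with the boundary condition unless $U$ is constant.

## 3 Preliminaries

We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on the system, the pair and the fixed kernels below.

Introduce coordinates $z=(s,y)$ by
$$(t,x)=s\,(1,\lambda_1(U_*))+Ly\,(1,\lambda_2(U_*)),$$
with $L>0$ to be chosen. Identify states with their Riemann coordinates $U=(a,b)$, where $U_*=0$, $\partial_a\parallel r_1$ and $\partial_b\parallel r_2$. An entropy pair $(\eta,q)$ becomes a vector field $V=(P,Q)$ satisfying
$$Q_a=\alpha P_a,\qquad P_b=\beta Q_b. \tag{8}$$
Here $(1,\alpha(U))$ and $(\beta(U),1)$ are the characteristic directions, so $\alpha(0)=\beta(0)=0$. The production is $\operatorname{div}V(U)$.

After renaming $\delta$, all states lie in $[-\delta,\delta]^2$. Given a state $\bar U$, write $\hat U=(\hat a,\hat b)=U-\bar U$ and $\bar\alpha=\alpha(\bar U)$. Let $\mathcal E$ be the span of the constant fields, the two conservation laws, and the fields of $\eta_1,\eta_2$.

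**Lemma 8.** *One can choose $L$ and $(a,b)$ so that $\alpha_a(0)=\beta_b(0)=1$ and the following holds. There are fields $V_i^{\bar U}=(P_i,Q_i)\in\mathcal E$, $i=1,2$, depending smoothly on $\bar U$, with*
$$P_i=\frac{\hat a^i}{i}+O(\delta|\hat U|^{i+1}),\qquad Q_i-\bar\alpha P_i=\Pi_i(\hat U)+O(\delta|\hat U|^{i+1}), \tag{9}$$
*where, for constants $c_0$ and $|c_1|<1/3$,*
$$\Pi_1(a,b)=\tfrac12a^2+c_0ab,\qquad \Pi_2(a,b)=\tfrac13a^3+\tfrac12c_0a^2b+c_1b^3 .$$
*Moreover,*
$$\partial_{\bar a}V_i^{\bar U}=-\hat a^{i-1}(1,\bar\alpha)+O(|\hat U|^i),\qquad \partial_{\bar b}V_i^{\bar U}=O(|\hat U|^i). \tag{10}$$
*There are also fields $W_i^{\bar U}\in\mathcal E$ with the same properties after exchanging $(a,s,\alpha)$ with $(b,y,\beta)$. Their cubic coefficient $c_2$ satisfies $|c_2|<1/3$.*

The proof is a Taylor expansion, given in Appendix A. In the rest of this section we assume (A). Then for every constant state $\bar U$,
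$$|\operatorname{div}V_i^{\bar U}(U)|+|\operatorname{div}W_i^{\bar U}(U)|\lesssim\mu. \tag{11}$$

Fix an even probability density $\rho\in C_c^\infty(-1,1)$ with $\rho(0)>0$. Let $\langle f\rangle_h$ be the convolution of $f$ with $h^{-2}\rho(s/h)\rho(y/h)$. Let $\square_h(z)$ be the open square with centre $z$ and side $2h$, and let $[f]_h(z)$ be the mean of $f$ over it. Put $\mu_h(z)=\mu(\square_h(z))/h$.

**Lemma 9.** *Let $\square_h(z)\subset\Omega$, let $\bar U$ be a constant state, and let $f=\hat a^i$, $g=\hat b^j$ with $i,j\in\{1,2\}$. Then at $z$,*
$$|\langle fg\rangle_h-\langle f\rangle_h\langle g\rangle_h|+h\,|\partial_y\langle fg\rangle_h-\langle g\rangle_h\partial_y\langle f\rangle_h|\lesssim\delta\,[|\hat U|^{i+j}]_h+\mu_h, \tag{12}$$
$$h|\partial_s\langle a\rangle_h|+h|\partial_y\langle b\rangle_h|\lesssim\delta\,[|\hat U|]_h+\mu_h. \tag{13}$$

*Proof.* By scaling, take $h=1$ and $z=0$. Put $V=(P,Q)=iV_i^{\bar U}(U)$ and $W=(P',Q')=jW_j^{\bar U}(U)$. By (9),
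$$|P-f|+|Q|\lesssim\delta|\hat U|^i,\qquad |Q'-g|+|P'|\lesssim\delta|\hat U|^j .$$
Mollifying (11) with $i=j=1$ gives (13).

Let $\chi(s,y)$ be $\rho(s)\rho(y)$ or $\rho(s)\rho'(y)$, and let $p=(i+j)/i$. For (12) it suffices to bound
$$\int\chi PQ'-\int\chi P\int\rho(s)\rho(y)Q'$$
by a multiple of
$$\|Q\|_p\|W\|_{p'}+\|V\|_p\|P'\|_{p'}+\|W\|_\infty\|\operatorname{div}V\|_1+\|V\|_\infty\|\operatorname{div}W\|_1 .$$
By approximation on a slightly smaller square, we may assume that $V$ and $W$ are smooth.

Set $\bar P(y)=\int\rho(s)P\,ds$ and $\bar Q'(y)=\int\rho(s)Q'\,ds$. The operator
$$J\varphi(s,y)=\int\rho(s')\int_{s'}^s\varphi(s'',y)\,ds''\,ds'$$
is bounded on every $L^p$ space of the square. It satisfies $\partial_sJQ=Q$ and $P-\bar P=J\operatorname{div}V-\partial_yJQ$. Two integrations by parts give
$$\int\chi(P-\bar P)Q'=\int\chi\,\big(Q'\,J\operatorname{div}V+JQ\operatorname{div}W+QP'\big)+\int JQ\;\nabla\chi\cdot W,$$
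and this has the required bound.

It remains to treat $\int\chi\bar PQ'=\int\chi P\bar Q'$. Since
$$\partial_y\bar Q'=\int\big(\rho'(s)P'+\rho(s)\operatorname{div}W\big)\,ds,$$
the oscillation of $\bar Q'$ is $\lesssim\|P'\|_1+\|\operatorname{div}W\|_1$. We may therefore replace $\bar Q'$ by its mean $\int\rho(s)\rho(y)Q'$. ∎

Fix $0\le\zeta\in C_c^\infty(\Omega)$. After shrinking $\Omega$, we assume that it is bounded and that $\mu(\Omega)<\infty$. Extend $U$ by zero and set
$$E_p(\ell)=\sup_{|\xi|\le\ell}\int\zeta\,|D^\xi U|^p,\qquad p=3,4 .$$
Translating an integrand $f$ by $\xi$ changes $\int\zeta f$ by at most $|\xi|\|\nabla\zeta\|_\infty\|f\|_1$. We use this repeatedly. Since $\|D^\xi U\|_p\to0$ as $\xi\to0$, the triangle inequality gives, for $n\in\mathbb N$,
$$E_p(n\ell)\le n^pE_p(\ell)+n^{p+1}o(\ell),\qquad E_p(\ell)\lesssim\ell^{-2}\int_{|\xi|<\ell}\int\zeta|D^\xi U|^p\,d\xi+o(\ell). \tag{14}$$
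For the second inequality, write $\xi=\xi'+(\xi-\xi')$ and average over $|\xi'-\xi/2|<\ell/2$. The same argument applies to increments of one component along one axis. The terms $o(\ell)$ in (14) are also bounded by $\ell$ times a constant depending only on $\zeta$ and $|\Omega|$.

## 4 Proof of Theorem 3

The implication (C) ⟹ (A) is trivial. We assume (A) in Sections 4.1 and 4.2.

### 4.1 A fourth-order estimate

**Proposition 10.** *If $\delta$ is small, then $E_4(\ell)\le M\ell$ for all $\ell>0$. Apart from the system and the pair, $M$ depends only on $\zeta$, $\Omega$ and an upper bound for $\mu(\Omega)$.*

*Proof.* Let $H$ be small compared with $\operatorname{dist}(\operatorname{supp}\zeta,\partial\Omega)$, and let $h=\kappa H$ with $\kappa\le1/2$. The constants in $O(H)$ below have the same dependence as $M$. Define
$$\bar U=\langle U\rangle_H,\qquad d(z)=[\,|U-U(z)|^4]_{2H}(z)^{1/4},\qquad X_i(z)=V_i^{\bar U(z)}(U(z)).$$
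Then $\int\zeta d^4\lesssim E_4(H)+O(H)$, and
$$|\bar U(z')-U(z)|+H|\nabla\bar U(z')|\lesssim d(z)\qquad\text{for }z'\in\square_H(z). \tag{15}$$

*Step 1: upper bound.* Mollify (11) for $V_1$ on the scale $H$, with the state frozen at $\bar U(z)$. By (9),
$$|(1,\bar\alpha)\cdot\nabla\bar a|\lesssim(d^2+\mu_H)/H .$$
The fields $X_i$ are combinations of fields in $\mathcal E$ with smooth coefficients. So (10), (11) and (15) give, near $\operatorname{supp}\zeta$,
$$\operatorname{div}X_i=f_i+m_i,\qquad |f_i|\lesssim d^{i+1}/H, \tag{16}$$
where the measures $m_i$ have mass $\lesssim\mu(\Omega)$.

For $z_0,z_1\in\square_h(z)$, let $\Delta$ denote the value at $z_1$ minus the value at $z_0$. Put $\mathbf d=d(z_0)+d(z_1)$ and $\mathbf n=|\Delta U|+\kappa\mathbf d$. By (9) and (15),
$$|\Delta\bar U|\lesssim\kappa\mathbf d,\qquad|\Delta X_1|\lesssim\mathbf n,\qquad|\Delta X_2|\lesssim\mathbf d\,\mathbf n .$$

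Take $\xi=(0,\ell)$ and set $\Phi=\int_0^\ell X_1^s(s,y+\theta)\,d\theta$, where the superscript denotes the first component. For smooth fields,
$$\det(D^\xi X_1,D^\xi X_2)=\nabla\Phi\cdot D^\xi X_2-D^\xi X_2^s\int_0^\ell\operatorname{div}X_1(s,y+\theta)\,d\theta,$$
$$\int\zeta\,\nabla\Phi\cdot D^\xi X_2=-\int\Phi\,\nabla\zeta\cdot D^\xi X_2-\int D^{-\xi}(\zeta\Phi)\operatorname{div}X_2 .$$
Other directions of $\xi$ are obtained by rotation. Apply these identities to mollifications of the $X_i$ and pass to the limit. For $\xi\in\square_{2h}(0)$, the terms involving $m_i$ or the variation of $\zeta$ are $O(H)$. The remaining terms are bounded by
$$|\xi|\int_0^1\!\!\int\zeta\,\Big(|D^{-\xi}X_1(\cdot+\theta\xi)|\,|f_2|+|D^\xi X_2|\,|f_1(\cdot+\theta\xi)|\Big)\,d\theta .$$
Use (16) and Young's inequality $\kappa AB^3\le\varepsilon A^4+C_\varepsilon\kappa^{4/3}B^4$. For each $\varepsilon>0$ we obtain
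$$\Big|\int\zeta\det(D^\xi X_1,D^\xi X_2)\Big|\le\varepsilon E_4(h)+C_\varepsilon\kappa^{4/3}E_4(H)+O(H). \tag{17}$$

*Step 2: the leading polynomial.* For a pair of states, let
$$\mathcal D=\Delta a\,\Delta\Pi_2-\Delta\Pi_1\,\Delta(a^2/2).$$
This is a homogeneous quartic polynomial that vanishes to second order on the diagonal. Write $X_i=(P_i,R_i+\bar\alpha P_i)$. Then
$$\det(\Delta X_1,\Delta X_2)=\Delta P_1\Delta R_2-\Delta R_1\Delta P_2+\Delta\bar\alpha\,\big(P_2(z_1)\Delta P_1-P_1(z_1)\Delta P_2\big).$$
The last term is $O(\kappa\mathbf d^3\mathbf n)$. By (9), the other two equal $\mathcal D$, evaluated at the states $U(z_j)-\bar U(z_j)$, up to $O(\delta\mathbf d^4)$. Replacing $\bar U(z_j)$ by $\bar U(z)$ moves these states by $O(\kappa\mathbf d)$, in a region where $|\nabla\mathcal D|\lesssim\mathbf d^2\mathbf n$. So, with $\hat U=U-\bar U(z)$,
$$\det(\Delta X_1,\Delta X_2)=\mathcal D(\hat U(z_0),\hat U(z_1))+O(\delta\mathbf d^4+\kappa\mathbf d^3\mathbf n). \tag{18}$$

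*Step 3: coercivity.* Choose $z_0,z_1$ independently, with the density defining $\langle\cdot\rangle=\langle\cdot\rangle_h(z)$. Then $\frac12\mathbb E[\Delta f\Delta g]=\operatorname{Cov}(f,g)$. Put $\tilde U=U-\langle U\rangle$. The identity
$$\tfrac13\Delta a\,\Delta(a^3)-\tfrac14\big(\Delta(a^2)\big)^2=\tfrac1{12}(\Delta a)^4$$
leads to
$$\begin{aligned}\tfrac12\mathbb E\,\mathcal D={}&\tfrac1{12}\big(\langle\tilde a^4\rangle+3\langle\tilde a^2\rangle^2\big)+c_1\langle\tilde a\tilde b^3\rangle\\
&+\tfrac12c_0\big(\langle\hat a^2\rangle\operatorname{Cov}(\hat a,\hat b)-\langle\hat a\rangle\operatorname{Cov}(\hat a^2,\hat b)\big)\\
&+3c_1\big(\langle\hat b\rangle\operatorname{Cov}(\hat a,\hat b^2)-\langle\hat b\rangle^2\operatorname{Cov}(\hat a,\hat b)\big).\end{aligned} \tag{19}$$
By (12) and (15), the last two lines are $O(\delta[d^4]_h+\mu_h)$. Using (12) with the state $\langle U\rangle$, we also have
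$$3\langle\tilde a^2\rangle^2+3\langle\tilde b^2\rangle^2\ge6\langle\tilde a^2\rangle\langle\tilde b^2\rangle=6\langle\tilde a^2\tilde b^2\rangle+O(\delta[d^4]_h+\mu_h).$$

Add (19) to its counterpart for the second family. Up to the same error, twelve times the sum is at least the average of
$$\tilde a^4+\tilde b^4+6\tilde a^2\tilde b^2+12c_1\tilde a\tilde b^3+12c_2\tilde a^3\tilde b .$$
This polynomial is bounded below by
$$(|\tilde a|-|\tilde b|)^4+\big(4-12\max(|c_1|,|c_2|)\big)\,|\tilde a\tilde b|\,|\tilde U|^2\gtrsim|\tilde U|^4 .$$

*Step 4: iteration.* Integrate in $z$ against $\zeta$, and use (17) and (18). The density of $z_1-z_0$ is $\gtrsim h^{-2}$ on a disc of radius comparable to $h$. So (14) gives $E_4(h)\lesssim\int\zeta\langle|\tilde U|^4\rangle+O(H)$. For a small fixed $\varepsilon$ we arrive at
$$E_4(\kappa H)\le C(\kappa^{4/3}+\delta)E_4(H)+O(H).$$
Choose $\kappa$, and then $\delta$, so that the coefficient is at most $\kappa/2$. Then $E_4(\kappa^nH)/(\kappa^nH)$ is bounded in $n$. Since $E_4$ is monotone and bounded, the proposition follows. ∎

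### 4.2 Proof of (A) ⟹ (B) in Theorem 3

**Proposition 11.** *If $\delta$ is small, then $\limsup_{\ell\to0}E_3(\ell)/\ell\lesssim\int\zeta\,d\mu$.*

Let $0<r<h<1$ be parameters, with $h$ small. Constants $C_r$ may depend on both, but the constants in $\lesssim$ depend on neither.

Until the end of Lemma 13 we work with the rescaled solution $U(H\,\cdot)$ and the measure $H^{-1}\mu(H\,\cdot)$, still denoted by $U$ and $\mu$. We consider centres $(s,y)\in H^{-1}\operatorname{supp}\zeta$. For small $H$, the square $\square_{R+1}(s,y)$ lies in the rescaled domain, where $R$ is a fixed positive multiple of $1/H$. Put $\tau=e^{-R/4}$.

Write $\langle\cdot\rangle=\langle\cdot\rangle_r$ and $(A,B)=\langle U\rangle$. Define the central moments
$$e=\tfrac12\langle(a-A)^2\rangle,\qquad g=\tfrac13\langle(a-A)^3\rangle+c_1\langle(b-B)^3\rangle,\qquad S=\langle|U-(A,B)|^3\rangle,$$
in which $(A,B)$ is frozen at the point of evaluation. Then $e^{3/2}+|g|\lesssim S$.

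Given a centre $(s,y)$, set
$$w(y')=\frac1{\pi\cosh(y'-y)},\qquad [\![f]\!]=\int w(y')f(s,y')\,dy',\qquad \bar U=([\![A]\!],[\![B]\!]).$$
Note that $|w'|+|w''|\lesssim w$, and that the values of $w$ on an interval of length $4$ are comparable. With $u=A-\bar a$, define
$$p_1=u,\qquad p_2=\tfrac12u^2+e=\tfrac12\langle(a-\bar a)^2\rangle,\qquad p_3=\tfrac13u^3+2ue+g,$$
$$f_i=(\partial_s+\bar\alpha\,\partial_{y'})p_i+\partial_{y'}p_{i+1}\qquad(i=1,2). \tag{20}$$
In (20), $\bar U$ is held fixed while differentiating. Finally, let $\varpi(y')=e^{|y'-y|/4}$ and
$$\omega=\big(\tau^2+2[\![p_2]\!]\big)^{1/2},$$
$$\Gamma=\tau^3+\frac1r\int_{|s'-s|<r}\frac{|U-\bar U|^3}{\varpi}\,ds'dy',\qquad \mathfrak m=\tau+\int_{|s'-s|<r}\frac{d\mu}{\varpi}.$$
Jensen's inequality gives $\omega+|\partial_y\bar\alpha|\lesssim\Gamma^{1/3}$.

**Lemma 12.** *We have*
$$\omega[\![|f_1|]\!]+[\![|f_2|]\!]\le C_r(\delta\Gamma+\mathfrak m). \tag{21}$$

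*Proof.* All derivatives of mollified quantities that occur below are bounded by $C_r$. The pointwise bounds we prove are therefore trivial for $|y'-y|>R$, where $\varpi\mathfrak m\ge1$. At the other points $(s,y')$, Lemma 9 applies, and
$$[|U-\bar U|^3]_r\le C_r\varpi\Gamma,\qquad \mu_r\le C_r\varpi\mathfrak m .$$
By (13), $|\partial_{y'}B|\le C_r\varpi(\delta\Gamma^{1/3}+\mathfrak m)$. Integrating gives the same bound for $|B-\bar b|$.

Fix $(s,y')$, and mollify (11) with the constant state $\bar U'=(\bar a,B(s,y'))$. In this paragraph $\hat U=U-\bar U'$. By (9), at this point
$$\big|(\partial_s+\alpha(\bar U')\partial_{y'})p_i+\partial_{y'}\langle\Pi_i(\hat U)\rangle\big|\le C_r\big(\delta[|\hat U|^{i+1}]_r+\mu_r\big).$$
Since $\langle\hat b\rangle=0$ there, (12) gives the same bound for $\partial_{y'}\langle\hat a^i\hat b\rangle$. The derivative of $\langle\hat b^3\rangle$ differs from that of the third central moment of $b$ by $3\langle\hat b^2\rangle\partial_{y'}B$. By (13), this difference obeys the bound for $i=2$. We may thus replace $\langle\Pi_i\rangle$ by $p_{i+1}$.

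Replacing $\alpha(\bar U')$ by $\bar\alpha$ costs at most $C_r|B-\bar b|\,[|a-\bar a|^i]_r$. Also $[|\hat U|^3]_r\lesssim[|U-\bar U|^3]_r$. Altogether,
$$|f_i|\le C_r\varpi^2\big(\delta\Gamma^{(i+1)/3}+\mathfrak m\big).$$
Since $[\![\varpi^2]\!]\lesssim1$ and $\omega\lesssim\min(1,\Gamma^{1/3})$, this proves (21). ∎

Subscripts $0$ and $1$ on $w,u,e,g$ will denote evaluation at $y_0$ and $y_1$. Set
$$k(\ell)=\operatorname{sgn}(\ell)\,(1-|\ell|/h)_+,\qquad K(y_0,y_1)=w_0w_1\,k(y_1-y_0),$$
$$d\vartheta=h^{-1}w_0w_1\mathbf 1_{|y_1-y_0|<h}\,dy_0\,dy_1 .$$
The kernel $K$ is antisymmetric. The measure $\vartheta$ is symmetric, with marginals comparable to $w^2$. Define the interaction functional and its normalized flux by
$$I=\iint K\,p_1(y_0)\,p_2(y_1)\,dy_0\,dy_1,\qquad \mathcal J=\frac I\omega\,(1,\bar\alpha).$$
Let $A_h$ and $u_h$ be the averages of $A$ and $u$ over $(y'-h,y'+h)$, at fixed $s$.

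**Lemma 13.** *If $h$ is small, then $|\mathcal J|\lesssim\Gamma^{2/3}$ and*
$$\begin{aligned}\int|A(y_1)-A(y_0)|^3d\vartheta\le{}&48h^{-3/8}\operatorname{div}\mathcal J+Ch^{9/8}\Gamma+Ch^{1/8}[\![|A-A_h|^3]\!]\\&+Ch^{-3}r^{-1/2}[\![S]\!]+C_r(\delta\Gamma+\mathfrak m).\end{aligned} \tag{22}$$

*Proof.* Put
$$T=\int(u_1-u_0)^4d\vartheta,\qquad \mathcal R=h^{3/2}\omega\Gamma+h^{-2}r^{-1/2}\omega[\![S]\!].$$
The function $p_2$ is a mollification in $y'$, on the scale $r$, of a nonnegative function. Hence $wp_2\lesssim\omega^2/r$. Likewise $wu_h^2\lesssim\omega^2/h$. It follows that
$$[\![u_h^4]\!]\lesssim h^{-1/2}\omega\int w^{1/2}|u_h|^3\lesssim h^{-1/2}\omega\Gamma,\qquad \int w^2e^2\lesssim r^{-1/2}\omega[\![S]\!].$$
We also have $\int w^2(u-u_h)^4\lesssim T$. Therefore
$$h^2[\![u_h^4]\!]+h^{-2}\int w^2e^2\lesssim\mathcal R,\qquad h^2\int w^2u^4\lesssim h^2T+\mathcal R. \tag{23}$$
Since $k$ is odd, the marginal $m(y_1)=\int K\,dy_0$ satisfies $|m|+|m'|\lesssim h^2w^2$.

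*Step 1: the size of $I$.* We claim that
$$|I|\lesssim h^{1/2}\omega^3,\qquad |I|\lesssim h\,\omega\,(T+\mathcal R)^{1/2}. \tag{24}$$
The first bound follows from $|\int w_0k(y_1-y_0)u_0\,dy_0|\lesssim h^{1/2}\omega$. It also gives the bound on $\mathcal J$. For the second, antisymmetry yields
$$I=\tfrac16\int mu^3-\tfrac1{12}\iint K(u_1-u_0)^3+\iint Ku_0e_1 .$$
Apply the Cauchy–Schwarz inequality to each term, using (23) and $|K|\,dy_0dy_1\le h\,d\vartheta$.

*Step 2: the derivative of $I$.* Let $\mathsf D=\partial_s+\bar\alpha\,\partial_y$ act on functions of the centre. The kernels depend only on $y_j-y$. So $\mathsf D$ acts on the $p_i$ as the operator in (20), apart from their dependence on $\bar a$. Integrating by parts and using antisymmetry,
$$\mathsf DI=\mathcal M+\iint K\,\big(f_1(y_0)p_2(y_1)+p_1(y_0)f_2(y_1)\big)-\mathsf D\bar a\int mp_2,$$
where
$$\mathcal M=\iint\partial_{y_1}K\,\big(p_1(y_0)p_3(y_1)-p_2(y_0)p_2(y_1)\big).$$
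By (20), $|\mathsf D\bar a|\lesssim\omega^2+[\![|f_1|]\!]$. Since $h^2\omega^4\lesssim\mathcal R$, Lemma 12 gives
$$|\mathsf DI-\mathcal M|\le C\mathcal R+C_r\omega(\delta\Gamma+\mathfrak m).$$

The part of the integrand of $\mathcal M$ that does not involve $e$ or $g$ is
$$\tfrac13u_0u_1^3-\tfrac14u_0^2u_1^2=G+\tfrac18u_1^4-\tfrac1{24}u_0^4,\qquad G=-\tfrac1{24}(u_1-u_0)^3(3u_1+u_0).$$
The term $u_0^4$ integrates to zero against $\partial_{y_1}K$. The term $u_1^4$ gives $\int m'u^4=O(h^2T+\mathcal R)$.

Now $k'$ is twice the Dirac mass at $0$ minus $h^{-1}\mathbf 1_{(-h,h)}$. The function $G$ vanishes on the diagonal, and its symmetric part is $-\frac1{24}(u_1-u_0)^4$. Thus
$$\iint w_0w_1k'\,G=\frac T{24}.$$
By Hölder's inequality and (23),
$$\Big|\iint w_0w_1'k\,G\Big|\lesssim hT^{3/4}\Big(\int w^2u^4\Big)^{1/4}\lesssim h^{1/2}(T+\mathcal R).$$

The rest of the integrand is
$$u_0(2u_1e_1+g_1)-\tfrac12u_0^2e_1-\tfrac12u_1^2e_0-e_0e_1 .$$
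The measure $|\partial_{y_1}K|$ is supported in $\{|y_1-y_0|\le h\}$ and has marginals $\lesssim w^2$. For the term $u_0g_1$ we use $w^{1/2}|u|\lesssim r^{-1/2}\omega$. For the others we use $u^2e\le h^2u^4+h^{-2}e^2$ and (23). These terms contribute $O(h^2T+\mathcal R)$. Hence
$$\mathsf DI\ge\big(\tfrac1{24}-Ch^{1/2}\big)T-C\mathcal R-C_r\omega(\delta\Gamma+\mathfrak m). \tag{25}$$

*Step 3: the derivative of the weight.* Since $\partial_{\bar a}[\![p_2]\!]=-[\![u]\!]=0$, equation (20) gives
$$|\mathsf D\omega^2|\lesssim[\![|p_3|+|f_2|]\!]\lesssim\omega[\![u_h^4]\!]^{1/2}+[\![|A-A_h|^3+S+|f_2|]\!].$$
We insert this in
$$\omega\operatorname{div}\mathcal J=\mathsf DI-\frac{I\,\mathsf D\omega^2}{2\omega^2}+I\,\partial_y\bar\alpha .$$
The second bound in (24), together with (23), gives
$$|I|\,\big(\omega^{-1}[\![u_h^4]\!]^{1/2}+\Gamma^{1/3}\big)\lesssim(T+\mathcal R)^{1/2}\mathcal R^{1/2}.$$
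For the remaining terms we use the first bound in (24). With (21), (25) and Young's inequality, we find for small $h$ that
$$\frac T\omega\le48\operatorname{div}\mathcal J+C\frac{\mathcal R}\omega+Ch^{1/2}[\![|A-A_h|^3]\!]+C_r(\delta\Gamma+\mathfrak m).$$
Finally,
$$|u_1-u_0|^3\le h^{9/8}\omega^3+h^{-3/8}\,\frac{(u_1-u_0)^4}{\omega}.$$
Integrating this against $\vartheta$ proves (22). ∎

*Proof of Proposition 11.* Return to the unscaled variables and integrate (22) against $\zeta$. We keep $h$ and $r$ fixed and let $H\to0$.

The quantity $\Gamma-\tau^3$ is bounded by an average of cubed increments on the scale $H$. The averaging kernel has exponential moments bounded independently of $r$. By (14) and dominated convergence,
$$\int\zeta\,\Gamma\lesssim E_3(H)+o(H),\qquad \int\zeta\,\mathfrak m\le C_rH\int\zeta\,d\mu+o(H),$$
$$\int\zeta[\![S]\!]\lesssim E_3(rH)+o(H),\qquad\int\zeta[\![|A-A_h|^3]\!]\lesssim E_3(hH)+o(H).$$
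The divergence contributes at most $C_rH\int|\nabla\zeta|\,\Gamma^{2/3}=o(H)$.

Up to $CE_3(rH)+o(H)$, we may exchange $a$ and $A$. By the one-dimensional form of (14), the integrated left side of (22) therefore controls the increments of $a$ of length at most $hH$ in the $y$ direction. For the $s$ direction, (13) and the trivial bound $H|\partial_sA|\le C_r$ give
$$\int\zeta\,(H|\partial_sA|)^3\le C_r\delta E_3(H)+C_rH\int\zeta\,d\mu+o(H).$$
The same argument applies to $b$, with the axes exchanged. Consequently,
$$\begin{aligned}E_3(hH)\le{}&(Ch^{9/8}+C_r\delta)E_3(H)+Ch^{1/8}E_3(hH)\\&+Ch^{-3}r^{-1/2}E_3(rH)+C_rH\int\zeta\,d\mu+o(H).\end{aligned} \tag{26}$$
Choose $h$, then $r$, then $\delta$, so that
$$2Ch^{1/8}+Ch^{-15/4}r^{1/4}+C_r\delta/h\le\tfrac12 .$$

For $\varepsilon>0$ and a small fixed $H_0$, put
$$N_\varepsilon=\sup_{0<\ell\le H_0}\frac{E_3(\ell)}{\ell+\varepsilon\ell^{3/4}}.$$
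This is finite by Proposition 10 and Hölder's inequality. The denominator $\phi(\ell)$ satisfies
$$\phi(H)\le h^{-1}\phi(hH),\qquad \phi(rH)\le(r/h)^{3/4}\phi(hH).$$
Use (26) for $\ell=hH\le hH_0$, and the boundedness of $E_3$ for larger $\ell$. We get $N_\varepsilon\le\frac12N_\varepsilon+M$, with $M$ independent of $\varepsilon$.

Letting $\varepsilon\to0$ shows that $N=\limsup_{\ell\to0}E_3(\ell)/\ell$ is finite. Dividing (26) by $hH$ then gives $N\le\frac12N+C\int\zeta\,d\mu$. ∎

Proposition 11 is estimate (4), and it implies (B).

### 4.3 Proof of (B) ⟹ (C) in Theorem 3

We use the commutator argument of Constantin, E and Titi [CET], in the original variables. Let $U_\varepsilon$ be a mollification of $U$, and put $G_\varepsilon=F(U_\varepsilon)-F(U)_\varepsilon$. Then
$$\eta(U_\varepsilon)_t+q(U_\varepsilon)_x=\big(\nabla\eta(U_\varepsilon)G_\varepsilon\big)_x-D^2\eta(U_\varepsilon)[\partial_xU_\varepsilon,G_\varepsilon].$$
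We have $G_\varepsilon\to0$ in $L^1_{\mathrm{loc}}$. Taylor's formula and Hölder's inequality give
$$|\partial_xU_\varepsilon|\,|G_\varepsilon|\lesssim\varepsilon^{-3}\int_{|\xi|<\varepsilon}|D^\xi U|^3\,d\xi .$$
Hence, for test functions with $|\varphi|\le\zeta$,
$$|\langle\mu_\eta,\varphi\rangle|\lesssim\|D^2\eta\|_\infty\limsup_{\xi\to0}\frac1{|\xi|}\int\zeta|D^\xi U|^3 .$$
This proves (C). Combined with (4), it also proves (5). ∎

## 5 Proof of Theorem 4

By (5), every smooth entropy is conserved. The following lemma puts the kinetic construction of [PT] in the form we need.

**Lemma 14.** *Let $U$ conserve all smooth entropies in a convex open set $O$. For $|\nu|\le\delta$ there are Lipschitz functions $\phi_\nu,\chi_\nu$ on $O$ such that*
$$\nabla\chi_\nu=\mathbf 1_{a>\nu}\nabla\phi_\nu,\qquad \nabla\phi_\nu=(0,1)+O(\delta),\qquad \frac{\nabla\phi_{\nu'}-\nabla\phi_\nu}{\nu'-\nu}=(-1,0)+O(\delta). \tag{27}$$

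*Proof.* On a fixed small square of states, let $Z_\nu$ solve (8) with the Goursat data
$$Z_\nu(a,0)=(1,\alpha(\nu,0)),\qquad Z_\nu(\nu,b)=\varrho(b)\,(1,\alpha(\nu,b)).$$
Here $\varrho(0)=1$ and $\varrho'=\beta(\alpha\varrho)'$ along $a=\nu$, so the data are compatible with (8). This linear problem has a unique solution, smooth in $(\nu,a,b)$. At the origin, $Z_\nu=(1,0)$ and $\partial_\nu Z_\nu=(0,1)$.

Since $Z_\nu$ is parallel to $(1,\alpha)$ on $a=\nu$, the field $\int\varphi(\nu)\mathbf 1_{a>\nu}Z_\nu\,d\nu$ is a smooth solution of (8) for every test function $\varphi$. Thus $\mathbf 1_{a>\nu}Z_\nu(U)$ is divergence free for almost every $\nu$, and by right continuity for every $\nu$. So is $Z_\nu(U)$. Take $\chi_\nu$ and $\phi_\nu$ to be their stream functions. ∎

*Proof of Theorem 4.* Let $z$ be a Lebesgue point of $a$, and let $B_R(z)\subset\Omega$. Up to a translation, the map $(s,\phi_\nu)$ is $O(\delta)$-close to the identity in the Lipschitz seminorm. By (27), $\chi_\nu$ is independent of $s$ in these coordinates. So there is a Borel set $\mathcal S_\nu\subset\mathbb R$ with
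$$\mathbf 1_{a>\nu}=\mathbf 1_{\mathcal S_\nu}(\phi_\nu)\quad\text{a.e. in }B_{R/2}(z). \tag{28}$$

Let $z'\in B_{R/2}(z)$ be another Lebesgue point, and suppose $a(z)<\nu<\nu'<a(z')$. By (27), the map
$$\Big(\phi_\nu,\ \frac{\phi_{\nu'}-\phi_\nu}{\nu'-\nu}\Big)$$
is $O(\delta)$-close to a rotation in the Lipschitz seminorm. Hence $\Psi=(\phi_\nu,\phi_{\nu'})$ is bi-Lipschitz, and $\Psi(B_{R/2}(z))$ contains an open ball about $\Psi(z)$ of radius $\gtrsim(\nu'-\nu)R$.

By (28), every neighbourhood of the point $(\phi_\nu(z),\phi_{\nu'}(z'))$ meets $(\mathbb R\setminus\mathcal S_\nu)\times\mathcal S_{\nu'}$ in positive measure. This point cannot lie in the ball, for otherwise $a\le\nu$ and $a>\nu'$ would hold together on a set of positive measure. Therefore $|z-z'|\gtrsim(\nu'-\nu)R$.

The case $a(z)>a(z')$ is symmetric. We conclude that $|a(z)-a(z')|\lesssim|z-z'|/R$. The same proof applies to $b$. ∎

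## 6 Proof of Theorem 6

*Proof of Theorem 6.* The distribution $\mu_{uv}$ is the divergence of a bounded field. If it has a sign, test it with cutoffs that approach the arc $\{t=g(x)\}$ and have gradients bounded in $L^1$. This shows that it has finite mass near the arc.

In either case, $|\mu_{uv}|$ is a finite measure near the arc that gives no mass to $\partial\Omega$. By [AFP, Theorem 2.56], we can choose a point $z_0=(g(x_0),x_0)$ such that $m=g'(x_0)$ exists and
$$|\mu_{uv}|(B_\varrho(z_0)\cap\Omega)=o(\varrho).$$

Extend $\psi$ by $X_0z$ outside $\Omega$, and consider the rescalings
$$U(z_0+\varrho\,\cdot),\qquad \varrho^{-1}\big(\psi(z_0+\varrho\,\cdot)-\psi(z_0)\big).$$
By Proposition 10 and the Arzelà–Ascoli theorem, they converge along a subsequence $\varrho\to0$ to $U_\infty$ and $\psi_\infty$. The first convergence is in $L^1_{\mathrm{loc}}$ of the half-plane $O=\{t>mx\}$, and the second is locally uniform. We have $D\psi_\infty=X(U_\infty)$ in $O$ and $\psi_\infty(z)=X_0z$ on $\partial O$. The limit conserves the energy and $uv$. By (5), it conserves all entropies.

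Apply Lemma 14 in $O$. The function $n=t-mx$ satisfies $\partial_sn=1+mc\in[\frac12,\frac32]$. So for small $\delta$, the map $(n,\phi_\nu)$ is bi-Lipschitz from $O$ onto $(0,\infty)\times\mathbb R$. Hence (28) holds in all of $O$.

The maps $x\mapsto\phi_\nu(mx+n,x)$ are uniformly bi-Lipschitz and converge uniformly as $n\to0$. Approximating $\mathbf 1_{\mathcal S_\nu}$ in $L^1_{\mathrm{loc}}$ by continuous functions shows that its compositions with these maps converge in $L^1_{\mathrm{loc}}$. Integrate in $\nu$, and argue in the same way for $b$. We find that
$$(n,x)\mapsto U_\infty(mx+\varepsilon n,x)$$
converges in $L^1_{\mathrm{loc}}((0,1)\times\mathbb R)$ as $\varepsilon\to0$.

Now differentiate $\psi_\infty(mx+\varepsilon n,x)$ in $x$ and pass to the limit. This gives a state $U_0=(u_0,v_0)\in\overline B_\delta(U_*)$ with
$$X(U_0)\,(m,1)^T=X_0\,(m,1)^T .$$
The boundary condition gives $\int_\Omega X(U)=|\Omega|X_0$. Therefore
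$$\int_\Omega\big(X(U)-X(U_0)\big)(m,1)^T=0 .$$
Multiplying on the left by $(-u_0,-\sigma(v_0),1)$, we obtain
$$\int_\Omega\Big(\mathcal H+m\,(u-u_0)\big(\sigma(v)-\sigma(v_0)\big)\Big)=0,$$
where
$$\mathcal H=\tfrac12(u-u_0)^2+\Sigma(v)-\Sigma(v_0)-\sigma(v_0)(v-v_0)\gtrsim|U-U_0|^2 .$$
The second term in the integral is at most $|m|\,(c+O(\delta))\,\mathcal H\le\frac34\mathcal H$ in absolute value. So $U=U_0$ almost everywhere, and $\psi(z)=X_0z$. ∎

*Proof of Corollary 7.* We may assume that $\delta$ is small. Take the solutions of [LP3] on $\{|z|<1\}$ and on $\{1<|z|<2\}$. They agree on the unit circle, so together they solve (7) on $\{|z|<2\}$. By Theorem 6, $\mu_{uv}$ is not a finite measure on the unit disc. By Theorem 3, $U\notin B^{1/3}_{3,\infty,\mathrm{loc}}(\{|z|<2\})$. ∎

## Appendix A. Computations for Lemma 8 and the $p$-system

*Proof of Lemma 8.* Write $\lambda_i^*=\lambda_i(U_*)$. In the coordinates $(s,y)$ we have $\eta=P+LQ$ and
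$$\alpha=\frac{\lambda_1-\lambda_1^*}{L(\lambda_2^*-\lambda_1)},\qquad\beta=\frac{L(\lambda_2^*-\lambda_2)}{\lambda_2-\lambda_1^*}.$$
Differentiating (8) shows that, at any state where $\nabla V=0$,
$$P_{ab}=Q_{ab}=0,\qquad Q_{aa}=\alpha P_{aa},\qquad P_{bb}=\beta Q_{bb}. \tag{29}$$

Let $V^*$ and $W^*$ be the fields of $\theta_1/(L\Lambda)^2$ and $L^3\theta_2/\Lambda^2$ that vanish at $U_*$. By (2) and (29), we can parametrize the Riemann invariants so that:

- on $\mathcal C_1=\{b=0\}$, the first component of $V^*$ equals $a^2/2$, and $a=\nu/(L\Lambda)+O(\nu^2)$;
- on $\mathcal C_2=\{a=0\}$, the second component of $W^*$ equals $b^2/2$, and $b=-L\nu/\Lambda+O(\nu^2)$.

Then $\alpha_a(0)=\beta_b(0)=1$.

On $\mathcal C_2$ we have $V^*=(0,c_1b^3)+O(b^4)$, and on $\mathcal C_1$ we have $W^*=(c_2a^3,0)+O(a^4)$. Comparison with (2) gives
$$c_1=-L^{-6}\Lambda\gamma_1,\qquad c_2=L^6\Lambda\gamma_2 .$$
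By (3), we can choose $L$ so that $|c_1|,|c_2|<1/3$.

The map $V\mapsto(V,P_a,P_{aa},Q_b,Q_{bb})(\bar U)$ from $\mathcal E$ to $\mathbb R^6$ is onto for $\bar U=0$. Since $\dim\mathcal E\le6$, it is an isomorphism for all small $\bar U$. Define $V_1^{\bar U}$ by $P_a=1$, and $V_2^{\bar U}$ by $P_{aa}=1$, with all other entries zero. By (8) and (29),
$$V_i^{\bar U}(U)=\frac{\hat a^i}{i}\,(1,\bar\alpha)+O(|\hat U|^{i+1}).$$
The remainder is smooth in $(\bar U,U)$, and this gives (10).

The Taylor coefficients of order $i+1$ depend smoothly on $\bar U$. So for (9) it suffices to compute them at $\bar U=0$. There $\alpha=a+c_0b+O(|U|^2)$, with $c_0=\alpha_b(0)$.

We have $\partial_bP_i=\beta\,\partial_bQ_i=O(|U|^{i+1})$. Also $P_1(a,0)=a+O(a^3)$, and $P_2(a,0)=a^2/2$ because $V_2^0=V^*$. Hence $P_i=a^i/i+O(|U|^{i+2})$. It follows that
$$\partial_aQ_i=(a+c_0b)\,a^{i-1}+O(|U|^{i+1}).$$
Together with $Q_1(0,b)=O(b^3)$ and $Q_2(0,b)=c_1b^3+O(b^4)$, this gives $Q_i=\Pi_i+O(|U|^{i+2})$. The construction of $W_i^{\bar U}$ is symmetric. ∎

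*The $p$-system.* Translate so that $u_*=v_*=0$, which does not change the span in Definition 1. Put $c'=\sigma''(0)/(2c)$. The span contains
$$\Theta_\pm=\tfrac12(u\pm cv)^2+\tfrac13cc'v^3+O(v^4).$$
Up to $O(v^2)$, we have $u=cv$ and $\nu=-c'v$ on $\mathcal C_1$, while $u=-cv$ and $\nu=c'v$ on $\mathcal C_2$. Therefore
$$\theta_1=\frac{c'^2}{4c^2}\,\Theta_+,\qquad\theta_2=\frac{c'^2}{4c^2}\,\Theta_-,\qquad\gamma_1=-\gamma_2=\frac1{12c}.$$
Since $\Lambda=2c$, we get $9\Lambda^2|\gamma_1\gamma_2|=1/4$.
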